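# Asymptotic cohomological functions are limits in characteristic zero, but not in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a line bundle on a $d$-dimensional proper scheme $X$ over a field. In characteristic zero we prove that $h^i(X,L^n)/n^d$ converges for every $i$. In characteristic $p$ it is asymptotic to a periodic function of $\log_p n$, which is nonconstant already on a flag threefold. As an application, we obtain limits for the lengths of higher local cohomology modules of powers of ideals.

## 1. Introduction

Küronya [K] introduced the asymptotic cohomological functions
$$\widehat h^i(X,L)=\limsup_{n\to\infty}\frac{h^i(X,L^n)}{n^d/d!}.$$
A basic question is whether the limsup is a limit.

**Previous results.** For $i=0$ this function is the volume. It is a limit on projective varieties (see [La, §11.4]), on generically reduced proper schemes by work of Cutkosky, and on all proper schemes by a recent theorem of Li [Li]. The case $i=d$ and the case of surfaces follow by duality and Riemann–Roch.

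For intermediate $i$ in dimension at least three, convergence was known for special classes, such as toric varieties [HKP], abelian varieties and complex flag varieties [K]. Li reduces the general problem to reduced schemes and records, in July 2026, that it is open even for projective varieties. We settle it in every characteristic.

**Theorem A.** *Let $X$ be a proper scheme of dimension $d\ge1$ over a field $k$. Let $L$ be a line bundle, $\mathcal F$ a coherent sheaf, and $i\ge0$.*

1. *If $\operatorname{char}k=0$, then $\gamma=\lim_n h^i(X,\mathcal F\otimes L^n)/n^d$ exists and is finite. Moreover, there is a constant $C$ such that $h^i(X,\mathcal F\otimes L^n)\ge\gamma n^d-Cn^{d-1}$ for all $n\geq1$.*
2. *If $\operatorname{char}k=p>0$, there is a Lipschitz function $\varphi:\mathbb R\to\mathbb R$ with $\varphi(x+1)=\varphi(x)$ such that*
$$h^i(X,\mathcal F\otimes L^n)=\varphi(\log_pn)\,n^d+O(n^{d-1}).$$

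**Theorem B.** *Over any field of characteristic $p>0$, let*
$$X=\{x_0y_0+x_1y_1+x_2y_2=0\}\subset\mathbb P^2\times\mathbb P^2,\qquad L=\mathcal O_X(1,-1).$$
*Then*
$$\liminf_{n\to\infty}\frac{h^1(X,L^n)}{n^3}=0,\qquad \limsup_{n\to\infty}\frac{h^1(X,L^n)}{n^3}\ge\frac1{27}.$$
*In characteristic $p$, the function $\widehat h^i$ (for $0\le i\le d$) is a limit for all line bundles on all $d$-dimensional proper schemes if and only if $d\le2$ or $i\in\{0,d\}$.*

There is a parallel local problem. Let $I$ be an ideal in a $d$-dimensional local ring $(R,\mathfrak m)$, and let $\lambda$ denote length. Cutkosky, Herzog and Srinivasan [CHS, Theorem 1.7] proved that $\lambda(H^0_{\mathfrak m}(R/I^n))/n^d$ converges when $R$ is regular and essentially of finite type over a field of characteristic zero, and $R/I$ has an isolated singularity. Cutkosky [C] extended this to all ideals in analytically unramified rings.

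Dao and Montaño [DM, Question 1.1] asked about $H^i_{\mathfrak m}$ for $i>0$. They proved convergence for certain monomial ideals. For homogeneous ideals defining local complete intersections in projective space, they proved that the limsup is finite when $i<\dim R/I$. Kenkel [Ke] studied a determinantal case.

**Theorem C.** *Let $(R,\mathfrak m)$ be a Cohen–Macaulay local ring of dimension $d$, essentially of finite type over a field of characteristic zero. Let $I$ be a proper ideal of positive height. Suppose that $H^t_{\mathfrak m}(R/I^n)$ has finite length for all $t\le i$ and all $n\gg0$. Then*
$$\lim_{n\to\infty}\frac{\lambda(H^i_{\mathfrak m}(R/I^n))}{n^d}$$
*exists and is finite.*

For example, suppose that $R/I$ is equidimensional and that $I$ is locally a complete intersection away from $\mathfrak m$. Then each $R/I^n$ is generalized Cohen–Macaulay, so the theorem applies to every $i<\dim R/I$. This includes the ideal of every smooth projective variety in characteristic zero. We do not treat the case in which finite length is assumed only in the single degree $i$.

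We also obtain the existence of the "naive" Hilbert–Kunz multiplicity, which is defined only conditionally in [BLM, §4].

**Theorem D.** *Let $(R,\mathfrak m)$ be a local ring of dimension $d\geq1$, essentially of finite type over a field of characteristic zero. If $(g_1,\dots,g_s)$ is $\mathfrak m$-primary, then $\lambda(R/(g_1^n,\dots,g_s^n))/n^d$ converges.*

**Method.** To deduce Theorem C we use an idea from [CHS, Theorem 1.7]. There a length is transferred to a compactified blow-up and expressed, up to errors of lower order, through sections of powers of line bundles. Fujita approximation then supplies the limit. We carry out the corresponding transfer for higher cohomology in §6.

The new ingredient is a replacement for Fujita approximation. In characteristic zero, the function $f(n)=h^i(L^n)/n^d$ on a projective variety satisfies
$$f(pn)\le f(n)+C/n\quad\text{for all primes }p\ge p_0(n),$$
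with $C$ independent of $n$ and $p$. Since $f$ varies slowly, the prime number theorem then forces convergence.

Two ideas in the proof of this inequality come from elsewhere. Comparing a Frobenius pushforward with a free module goes back to Monsky [M]. Totaro [T] used reduction modulo $p$ and semicontinuity to propagate the vanishing of cohomology from one power of a line bundle to higher powers.

## 2. Reductions

We prove Theorem A for a class of complexes, as the local applications require. A *datum* on $X$ consists of line bundles $L,M_1,\dots,M_r$, with $r\ge0$, and sections $s_l\in H^0(X,M_l)$. For $n\ge1$ put
$$K_n=L^n\otimes\bigotimes_{l=1}^r\big[\mathcal O_X\xrightarrow{\ s_l^n\ }M_l^n\big],$$
where each bracket lies in degrees $0$ and $1$. The terms of $K_n$ are direct sums of the bundles $N_J^n$, where
$$N_J=L\otimes\bigotimes_{l\in J}M_l,\qquad J\subset\{1,\dots,r\}.$$
For a complex, $h^i$ denotes the dimension of hypercohomology.

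**Theorem A′.** *Theorem A holds with $K_n$ in place of $L^n$, for any datum on a proper scheme of dimension at most $d$.*

Extending the ground field does not change $h^i$. So in §§2–5 we assume that $k$ is algebraically closed.

We use the standard estimate
$$h^j(X,\mathcal G\otimes N^n)=O(n^{e})\quad\text{if }\dim\operatorname{Supp}\mathcal G\le e,\tag{1}$$
valid for a coherent sheaf $\mathcal G$ and a line bundle $N$ on a proper scheme ([La, Example 1.2.33], [Li, §2]). Filtering $K_n$ by its terms gives the same estimate for $\mathcal G\otimes K_n$.

**Lemma 1.** *Let $X$ be proper of dimension at most $d$.*

1. *If a map $\mathcal G\to\mathcal G'$ of coherent sheaves is an isomorphism at the generic points of all $d$-dimensional components, then $h^i(\mathcal G\otimes K_n)=h^i(\mathcal G'\otimes K_n)+O(n^{d-1})$.*
2. *If $X$ is integral of dimension $d$ and $\mathcal G$ has rank $\ell$, then $h^i(\mathcal G\otimes K_n)=\ell\,h^i(K_n)+O(n^{d-1})$.*

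*Proof.* For the first part, apply (1) to the kernel and cokernel. For the second, map $\mathcal G$ and $\mathcal O_X^\ell$ to the constant sheaf $k(X)^\ell$ by generic isomorphisms. The sum of the two images is coherent, and the first part applies to both maps into it. ∎

For line bundles, the reduction to reduced schemes is due to Li [Li]. We need a version for $K_n$ with an error term. Like Li, we modify $X$ so that it retracts onto its reduction.

**Lemma 2.** *In the setting of Theorem A′, there are finitely many integral projective varieties $Y_j$ of dimension $d$, morphisms $\pi_j:Y_j\to X$ and integers $\ell_j\ge0$ such that*
$$h^i(X,\mathcal F\otimes K_n)=\sum_j\ell_j\,h^i(Y_j,\pi_j^*K_n)+O(n^{d-1}).$$

*Proof.* Let $Z$ be a $d$-dimensional component of $X$, with reduced structure and generic point $\eta$. The ring $\Lambda=\mathcal O_{X,\eta}$ is Artinian. Since $k(Z)/k$ is separable, the residue map $x\mapsto\bar x$ has a $k$-algebra section $\sigma:k(Z)\to\Lambda$.

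Cover $Z$ by finitely many affine open sets $U_\alpha\subset X$ that contain $\eta$ and trivialize $L,M_1,\dots,M_r$. For each of these bundles $N$, fix a basis of $N_\eta$. For $N=M_l$, choose $s_l$ whenever it is a basis. A chosen generator of $N|_{U_\alpha}$ is then identified with a unit $e_{N,\alpha}\in\Lambda$.

Consider the following finitely many nilpotent elements of $\Lambda$:

- $x-\sigma(\bar x)$, where $x$ runs through finite sets of $k$-algebra generators of the rings $\mathcal O(U_\alpha)$;
- $e_{N,\alpha}/\sigma(\bar e_{N,\alpha})-1$, for all $N$ and $\alpha$.

Let $\mathcal A$ be the $\mathcal O_X$-subalgebra that they generate in the constant sheaf $\Lambda$ on $Z$. It is coherent, because the generators are nilpotent. Thus $b:X'=\operatorname{Spec}\mathcal A\to X$ is finite, $\mathcal A_\eta=\Lambda$, and $X'_{\rm red}=Z$.

The first family of generators ensures that $\sigma$ maps $\mathcal O_Z(U_\alpha\cap Z)$ into $\mathcal A(U_\alpha)$. Hence $\sigma$ defines a retraction $\rho:X'\to Z$. It is proper and bijective, so it is finite.

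The second family ensures that $e_{N,\alpha}$ and $\sigma(\bar e_{N,\alpha})$ generate the same $\mathcal A$-submodule of $\Lambda$. This identifies $b^*N$ with $\rho^*(N|_Z)$. If $s_l$ is a basis at $\eta$, then $b^*s_l$ and $\rho^*(s_l|_Z)$ both correspond to $1\in\Lambda$. Otherwise the $n$th powers of both vanish for $n\gg0$. Therefore $b^*K_n\cong\rho^*(K_n|_Z)$ for $n\gg0$, and the projection formula gives
$$h^i(X,b_*b^*\mathcal F\otimes K_n)=h^i(Z,\rho_*b^*\mathcal F\otimes K_n|_Z).$$

Now apply Lemma 1(1) to $\mathcal F\to\bigoplus_Z b_*b^*\mathcal F$, and Lemma 1(2) on each $Z$. Finally, Chow's lemma gives a birational morphism $\pi:Y\to Z$ with $Y$ integral and projective. The cone of $\mathcal O_Z\to R\pi_*\mathcal O_Y$ has cohomology supported in dimension less than $d$. By (1), replacing $Z$ with $Y$ changes $h^i$ by $O(n^{d-1})$. ∎

It therefore suffices to prove Theorem A′ when **$X$ is integral and projective of dimension $d$ and $\mathcal F=\mathcal O_X$**. We assume this through §4 and put
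$$f(n)=h^i(X,K_n)/n^d.$$
By (1), $f$ is bounded.

**Lemma 3.** *There is a constant $C_0$ with $|f(n+1)-f(n)|\le C_0/n$ for all $n\ge1$.*

*Proof.* It suffices to show that $h^i(K_{n+1})-h^i(K_n)=O(n^{d-1})$ for every $i$. If some $s_l$ is zero, then $K_n$ is a direct sum of shifts of the complexes of two data with fewer sections. So we may assume that all $s_l$ are nonzero.

The chain maps $(1,s_l):[\mathcal O\to M_l^n]\to[\mathcal O\to M_l^{n+1}]$ give an injection $L\otimes K_n\to K_{n+1}$. On the summand indexed by $J$, its cokernel is $\mathcal G_J\otimes N_J^n$. Here $\mathcal G_J$ is the cokernel of $\prod_{l\in J}s_l:L\to N_J$, which is independent of $n$ and supported in dimension less than $d$. By (1) and Lemma 1(2),
$$h^i(K_{n+1})=h^i(L\otimes K_n)+O(n^{d-1})=h^i(K_n)+O(n^{d-1}).\qquad∎$$

## 3. A Frobenius estimate independent of the characteristic

Choose a very ample line bundle $B$ such that every $A_J=N_J\otimes B$ is ample and
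$$H^j(X,A_J^a\otimes B^b)=0\qquad(j>0,\ \ a,b\ge0,\ \ a+b>0).\tag{V}$$
To see that $B$ exists, take $H$ very ample with all $N_J\otimes H$ ample. Fujita's vanishing theorem [La, Theorem 1.4.35 and Remark 1.4.36] gives $m_0\ge1$ such that $H^{m_0}\otimes D$ has no higher cohomology for any nef line bundle $D$. Then $B=H^{m_0+1}$ works.

Let $P_J(a,b)=\chi(A_J^a\otimes B^b)$. This is a polynomial of degree at most $d$.

**Proposition 4.** *Suppose that $\operatorname{char}k=p>0$. There is a constant $C$, depending only on $d$ and the family of polynomials $(P_J)_J$, such that*
$$|f(qn)-f(n)|\le C/n\qquad\text{for all }n\ge1\text{ and all }q=p^e.$$

*Proof.* All constants in this proof depend only on $d$ and $(P_J)_J$. We allow $e=0$.

Let $\Phi$ be the $e$th iterate of the absolute Frobenius of $X$, and put $E=\Phi_*\mathcal O_X$. Since $k$ is perfect, $E$ is coherent of rank $q^d$, and $\Phi_*$ preserves the dimensions of cohomology groups. We have $\Phi^*N=N^q$ for every line bundle $N$, and $\Phi^*K_n=K_{qn}$. Hence
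$$h^j(E\otimes N)=h^j(N^q),\qquad h^j(E\otimes K_n)=h^j(K_{qn}).\tag{2}$$

*Step 1: comparison with a sum of line bundles.* Put $c=d+1$. By (V) and (2), $H^j(E\otimes B^{c-j})=0$ for $1\le j\le d$. So $E\otimes B^c$ is $0$-regular in the sense of Castelnuovo and Mumford, and therefore globally generated. Choose $q^d$ sections that form a basis at the generic point. They give an exact sequence
$$0\to(B^{-c})^{\oplus q^d}\to E\to Q\to0.\tag{3}$$

*Step 2: positive twists of $Q$.* Fix $J$ and drop it from the notation. Let $a\ge1$ and $b\ge c$. By (V), (2) and (3), the sheaf $Q\otimes A^a\otimes B^b$ has no higher cohomology, and
$$h^0(Q\otimes A^a\otimes B^b)=P(qa,qb)-q^dP(a,b-c).$$
Let $P_{(t)}$ be the homogeneous part of $P$ of degree $t$. After division by $q^d$, the right side becomes
$$\big(P(a,b)-P(a,b-c)\big)+\sum_{t<d}(q^{t-d}-1)P_{(t)}(a,b).$$
This polynomial in $a,b$ has degree at most $d-1$, and its coefficients are bounded independently of $q$. Thus
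$$h^0(Q\otimes A^a\otimes B^b)\le C_1q^d(a+b)^{d-1}.\tag{4}$$

*Step 3: the twists $Q\otimes N^n$.* Choose $d+1$ sections of $B^{n+c}$ with no common zero. Their Koszul complex is locally split exact, so it remains exact after tensoring with $Q\otimes N^n=Q\otimes A^n\otimes B^{-n}$. We obtain a resolution
$$0\to Q\otimes N^n\to\mathcal T^0\to\dots\to\mathcal T^d\to0,$$
where
$$\mathcal T^j=\big(Q\otimes A^n\otimes B^{jn+(j+1)c}\big)^{\oplus\binom{d+1}{j+1}}.$$
By Step 2 the sheaves $\mathcal T^j$ have no higher cohomology. So $H^j(Q\otimes N^n)$ is a subquotient of $H^0(\mathcal T^j)$, and (4) gives
$$h^j(Q\otimes N^n)\le C_2q^dn^{d-1}.$$
Summing over the terms of $K_n$, we get $h^j(Q\otimes K_n)\le C_3q^dn^{d-1}$ for all $j$.

*Step 4: conclusion.* Tensor (3) with $K_n$. The long exact sequence and (2) give
$$\left|\frac{h^i(K_{qn})}{q^d}-h^i(B^{-c}\otimes K_n)\right|\le2C_3n^{d-1}.$$
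This also holds for $q=1$. Comparing the two inequalities and dividing by $n^d$ proves the proposition with $C=4C_3$. ∎

## 4. Proof of Theorems A′ and A

### Characteristic $p$

Extend $f$ to $[1,\infty)$ by linear interpolation. Lemma 3 gives
$$|f(t)-f(t')|\le2C_0|\log(t/t')|.$$
Together with Proposition 4 for $n=\lfloor t\rfloor$, this gives $|f(pt)-f(t)|\le C'/t$ for all real $t\ge1$. Hence
$$\varphi(x)=\lim_{e\to\infty}f(p^{x+e})\qquad(e\in\mathbb N)$$
exists, is Lipschitz, and satisfies $\varphi(x+1)=\varphi(x)$. Summing a geometric series gives $|f(n)-\varphi(\log_pn)|\le2C'/n$.

### Characteristic zero

Spread out $X$, the datum and $B$ over a finitely generated $\mathbb Z$-subalgebra $S\subset k$. After enlarging $S$, we have a flat projective morphism $\mathcal X\to\operatorname{Spec}S$ with geometrically integral fibres of dimension $d$, on which $B$ is relatively very ample and all $A_J$ are relatively ample.

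We first arrange that (V) holds on every geometric fibre. The bundle $\mathcal O(1)$ on $\mathbb P_{\mathcal X}(A_J\oplus B)$ is ample, and
$$H^j(\mathcal O(m))=\bigoplus_{a+b=m}H^j(\mathcal X,A_J^a\otimes B^b)\qquad(m\ge0).$$
By Serre vanishing, only finitely many of these summands with $j>0$ and $m>0$ are nonzero. They are finitely generated $S$-modules, and they are torsion by (V) on $X$. After inverting one element of $S$, they all vanish. Cohomology and base change now gives (V) on every geometric fibre.

The polynomials $P_J$ are the same on all fibres, by flatness. Consequently **Proposition 4 holds with one constant $C$ on all geometric fibres of positive characteristic**.

For $s\in\operatorname{Spec}S$, let $f_s$ be the function $f$ of the geometric fibre over $s$. Each $R\Gamma(\mathcal X,K_m)$ is a perfect complex whose formation commutes with base change. So $s\mapsto f_s(m)$ is upper semicontinuous, and
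$$f(m)\le f_s(m)\qquad\text{for all }s\text{ and all }m.$$

Fix $n$. There is a nonempty open set $U_n\subset\operatorname{Spec}S$ on which $f_s(n)=f(n)$. By Chevalley's theorem, its image in $\operatorname{Spec}\mathbb Z$ contains all primes $p\ge p_0(n)$. For such a prime, choose $s\in U_n$ of characteristic $p$. Then
$$f(pn)\le f_s(pn)\le f_s(n)+\frac Cn=f(n)+\frac Cn.\tag{5}$$

For large $m$, let $p$ be the largest prime with $pn\le m$. By the prime number theorem, $m/(pn)\to1$ as $m\to\infty$. Lemma 3 for $X$, together with (5), gives
$$f(m)\le f(pn)+C_0\frac{m-pn}{pn}\le f(n)+\frac Cn+o(1).$$
Thus
$$\limsup_{m\to\infty}f(m)\le f(n)+\frac Cn\qquad\text{for every }n\ge1.$$
Taking the liminf over $n$ shows that $f$ converges. The same inequality gives $f(n)\ge\gamma-C/n$ for the limit $\gamma$.

This proves Theorem A′. Theorem A is the case $r=0$. ∎

## 5. Proof of Theorem B

Line bundles on this threefold can have cohomology in two degrees in characteristic $p$. This goes back to Mumford and Griffith; see [GR] for the vanishing pattern and recursive character formulas. We prove the two facts we need directly. For $q=p^e$ with $e\ge1$, they are
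$$h^1(L^{q+1})=q(q+2),\tag{6}$$
$$h^1(L^{q+s})\ge\tfrac12(s+1)(q-s+1)(q+2)\qquad(1\le s\le q).\tag{7}$$
Formula (6) shows that the liminf is $0$. Formula (7) with $s=\lfloor q/2\rfloor$ shows that the limsup is at least $(1/8)/(3/2)^3=1/27$.

**Proof of (6).** The first projection $\pi:X\to\mathbb P^2$ identifies $X$ with $\operatorname{Proj}\operatorname{Sym}\mathcal Q$, where
$$0\to\mathcal O(-1)\to\mathcal O^3\to\mathcal Q\to0.$$
The tautological bundle is $\mathcal O_X(0,1)$. We have $\det\mathcal Q=\mathcal O(1)$ and $\mathcal Q^\vee=\mathcal Q(-1)$.

Write $\Gamma^a\mathcal Q=(\operatorname{Sym}^a\mathcal Q^\vee)^\vee$ for the divided power. For $n\ge2$ we have $\pi_*L^n=0$, and relative duality gives
$$R^1\pi_*L^n=(\operatorname{Sym}^{n-2}\mathcal Q)^\vee(n-1)=(\Gamma^{n-2}\mathcal Q)(1).$$

In a local basis of $\mathcal Q$, the natural map $\Gamma^a\mathcal Q\to\mathcal Q^{\otimes a}\to\operatorname{Sym}^a\mathcal Q$ is diagonal with entries $\binom aj$. For $a=q-1$ these entries are $(-1)^j$ modulo $p$, so the map is an isomorphism. The exact sequence
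$$0\to\mathcal O^{\binom q2}\to\mathcal O(1)^{\binom{q+1}2}\to(\operatorname{Sym}^{q-1}\mathcal Q)(1)\to0$$
now gives $h^1(L^{q+1})=3\binom{q+1}2-\binom q2=q(q+2)$.

**Proof of (7).** Let $T=k[x_0,x_1,x_2,y_0,y_1,y_2]$, let $\omega=\sum x_jy_j$, and let $M=H^3_{(y_0,y_1,y_2)}(T)$ with its bigrading. For $n\ge1$, the defining sequence of $X$ and the Künneth formula give $H^0(L^n)=H^3(L^n)=0$ and
$$0\to H^1(L^n)\to M_{(n-1,-n-1)}\xrightarrow{\ \omega\ }M_{(n,-n)}\to H^2(L^n)\to0.\tag{8}$$

Put $n=q+s$. To a form $g\in T_{(s,q-s)}$ associate the class
$$\left[\frac{g\,\omega^{q-1}}{(y_0y_1y_2)^q}\right]\in M_{(n-1,-n-1)}.$$
It is killed by $\omega$, because $\omega^q=\sum x_j^qy_j^q$. It is zero exactly when $g\omega^{q-1}\in(y_0^q,y_1^q,y_2^q)$.

Over the field $k(x_0,x_1,x_2)$, the linear forms $\omega,y_1,y_2$ are coordinates, and $(y_0^q,y_1^q,y_2^q)=(\omega^q,y_1^q,y_2^q)$. If the class vanishes, then $g\in(\omega,y_1^q,y_2^q)$ over this field. Since $g$ has $y$-degree less than $q$, it is divisible by $\omega$. By Gauss's lemma it is divisible by $\omega$ in $T$.

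So $(T/\omega T)_{(s,q-s)}$ embeds in $H^1(L^n)$. Its dimension is
$$\binom{s+2}2\binom{q-s+2}2-\binom{s+1}2\binom{q-s+1}2,$$
which equals the right side of (7).

**Other dimensions and degrees.** By (8), $h^2(L^n)-h^1(L^n)=1-n^2$. So $h^2(L^n)/n^3$ also fails to converge. On $X\times(\mathbb P^1)^{d-3}$, take the exterior product of $L$ with $u$ copies of $\mathcal O(-1)$ and $d-3-u$ copies of $\mathcal O(1)$. By the Künneth formula, convergence fails in degrees $u+1$ and $u+2$. This covers all $d\ge3$ and $1\le i\le d-1$.

For the converse, Lemma 2 reduces us to an integral projective variety $Y$. For $i=0$ the volume is a limit [Li]. For $i=d$, use $h^d(L^n)=h^0(\omega_Y\otimes L^{-n})$ and Lemma 1(2). For $d=2$ and $i=1$, use the fact that $\chi(L^n)$ is a polynomial in $n$. ∎

## 6. Local cohomology of powers

We first prove a linear bound on annihilators. This lets us replace local cohomology by Koszul cohomology, which we compute on a compactified blow-up as in [CHS].

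**Lemma 5.** *Let $(S,\mathfrak n)$ be a Noetherian local ring containing $\mathbb Q$, let $\mathcal E$ be coherent on $\mathbb P^h_S$, and let $a\ge0$. Suppose that every fibre of $\operatorname{Supp}\mathcal E$ over a nonmaximal prime is empty or has dimension less than $a$. Then there is $c$ such that*
$$\mathfrak n^{cn}H^a(\mathcal E(-n))=0\qquad\text{for all }n\ge1.$$

*Proof.* Let $W$ be the scheme-theoretic support of $\mathcal E$, and fix a prime $\mathfrak p\ne\mathfrak n$. Choose linear forms $z_1,\dots,z_a$ with rational coefficients that have no common zero on the fibre of $W$ over $\mathfrak p$. The image of $W\cap V(z_1,\dots,z_a)$ in $\operatorname{Spec}S$ is closed and misses $\mathfrak p$. So there is $g\in S\setminus\mathfrak p$ such that $g\mathcal O_W$ lies in the ideal sheaf generated by the $z_l$.

Choose $v\ge0$ such that $\mathcal E(w)$ has no higher cohomology for $w\ge v$, and put $m=n+v$. Consider the Koszul complex of $z_1^m,\dots,z_a^m$, placed in degrees $0,\dots,a$:
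$$\mathcal K:\quad\mathcal E(-n)\to\mathcal E(m-n)^{\oplus a}\to\dots\to\mathcal E(am-n).$$
Its cohomology sheaves are killed by the ideal sheaf generated by the $z_l^m$, and hence by $g^{(a+1)m}$. So its hypercohomology is killed by $g^{(a+1)^2m}$.

The terms in degrees $1,\dots,a$ have no higher cohomology. The subcomplex they form therefore has no hypercohomology in degree $a+1$, so $H^a(\mathcal K)\to H^a(\mathcal E(-n))$ is surjective. Thus $g^{c'n}$ kills $H^a(\mathcal E(-n))$, where $c'=(a+1)^2(v+1)$.

As $\mathfrak p$ varies, finitely many of these elements $g_1,\dots,g_w$ generate an ideal containing a power of $\mathfrak n$. Since $(g_1,\dots,g_w)^{wc'n}\subset(g_1^{c'n},\dots,g_w^{c'n})$, the lemma follows. ∎

**Lemma 6.** *Let $R$ and $I$ be as in Theorem C, and let $j<d$. Suppose that $H^t_{\mathfrak m}(I^n)$ has finite length for $t\le j$ and $n\gg0$. Then there is $c\ge1$ such that $\mathfrak m^{cn}H^t_{\mathfrak m}(I^n)=0$ for $t\le j$ and $n\gg0$.*

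*Proof.* Write $R$ as a quotient of a regular local ring $(S,\mathfrak n)$ containing $\mathbb Q$, and put $u=\dim S-j-1\ge0$. By local duality, $\operatorname{Ext}^v_S(I^n,S)$ has finite length for $v>u$ and $n\gg0$, and it suffices to annihilate these modules. In particular,
$$\operatorname{pd}_{S_{\mathfrak p}}(I^n)_{\mathfrak p}\le u\qquad(\mathfrak p\ne\mathfrak n,\ n\gg0).$$

Embed the blow-up $Y=\operatorname{Proj}\bigoplus I^n$ in $P=\mathbb P^h_S$. Let $y\in Y$ lie over $\mathfrak p\ne\mathfrak n$, and let $e(y)$ be the dimension of its closure in the fibre $\mathbb P^h_{\kappa(\mathfrak p)}$.

The coordinate ring of each standard chart of $Y$ is a direct limit of the modules $I^n$. Hence $\mathcal O_{Y,y}$ has flat dimension at most $u$ over $S_{\mathfrak p}$, and its $u$th syzygy over $\mathcal O_{P,y}$ is $S_{\mathfrak p}$-flat. The minimal free resolution of this syzygy therefore stays exact and minimal on the fibre. The local ring of the fibre at $y$ is regular of dimension $h-e(y)$, so
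$$\operatorname{pd}_{\mathcal O_{P,y}}\mathcal O_{Y,y}\le u+h-e(y).$$
Put $\mathcal E^b=\mathcal Ext^b_P(\mathcal O_Y,\omega_{P/S})$. The last inequality shows that every nonempty fibre of $\operatorname{Supp}\mathcal E^b$ over a nonmaximal prime has dimension at most $u+h-b$.

For $n\gg0$ we have $R\Gamma(Y,\mathcal O_Y(n))=I^n$. Duality on $P$ gives a spectral sequence
$$H^a(P,\mathcal E^b(-n))\ \Longrightarrow\ \operatorname{Ext}_S^{a+b-h}(I^n,S).$$
If $a+b-h>u$, then $a>u+h-b$, so Lemma 5 applies to that term. The number of terms is bounded independently of $n$, and the lemma follows. ∎

**Compactification.** Let $R$ be a $d$-dimensional local ring, essentially of finite type over a field $k$ of characteristic zero. As in [CHS], enlarge $k$ inside $R$ by adjoining lifts of a transcendence basis of the residue field. Then $R=\mathcal O_{V,v}$ for a closed point $v$ of a projective $k$-scheme $V$ of dimension $d$. For $R$-modules of finite length, $\dim_k$ equals $[R/\mathfrak m:k]$ times the length.

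Choose an ample line bundle $H$ on $V$ and global sections $x_1,\dots,x_r$ generating $\mathfrak m_v\otimes H$, where $\mathfrak m_v$ is the ideal sheaf of $v$. As sections of $H$, their only common zero is $v$. After trivializing $H$ at $v$, they generate $\mathfrak m$.

**Proof of Theorem C.** If $I$ is $\mathfrak m$-primary, the result follows from the Hilbert–Samuel polynomial. Otherwise $1\le\dim R/I\le d-1$. The top local cohomology of $R/I^n$ then has infinite length, so $i\le d-2$. Since $R$ is Cohen–Macaulay,
$$H^0_{\mathfrak m}(I^n)=0,\qquad H^{t+1}_{\mathfrak m}(I^n)\cong H^t_{\mathfrak m}(R/I^n)\quad(0\le t\le i).$$
Thus Lemma 6 applies with $j=i+1$. Let $c$ be its constant, and put $w=(j+1)c$.

For $n\gg0$, the complex $D_n=\tau_{\le j}R\Gamma_{\mathfrak m}(I^n)$ has cohomology only in degrees $0,\dots,j$, and $x_l^{cn}$ kills that cohomology. On such a complex, a composite of $j+1$ endomorphisms that vanish on cohomology is zero in the derived category, by induction using truncation triangles. Hence each $x_l^{wn}$ acts as zero on $D_n$ in the derived category. Taking successive cones, we obtain for the Koszul cochain complex
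$$\operatorname{Kos}(x_1^{wn},\dots,x_r^{wn};D_n)\cong\bigoplus_{l=0}^rD_n[-l]^{\oplus\binom rl}.$$

The Koszul complexes of $I^n$ and of $R\Gamma_{\mathfrak m}(I^n)$ on these elements are quasi-isomorphic. Truncating to $D_n$ does not change Koszul cohomology in degrees at most $j$. Therefore, for $t\le j$,
$$\lambda\big(H^t(x_1^{wn},\dots,x_r^{wn};I^n)\big)=\sum_{l=0}^t\binom rl\lambda\big(H^{t-l}_{\mathfrak m}(I^n)\big).\tag{9}$$

Extend $I$ to a coherent ideal sheaf $\mathcal I$ on $V$, and let $\pi:X\to V$ be its blow-up. On $X$ take the datum
$$L=\mathcal I\mathcal O_X,\qquad M_l=\pi^*H^w,\qquad s_l=\pi^*x_l^w.$$
For $n\gg0$ we have $R\pi_*L^n=\mathcal I^n$. By the projection formula, $R\pi_*K_n$ is the Koszul complex of the $x_l^{wn}$ on $\mathcal I^n$. This complex is exact away from $v$, so
$$H^t(X,K_n)\cong H^t(x_1^{wn},\dots,x_r^{wn};I^n).$$

By Theorem A′, the left side of (9), divided by $n^d$, has a finite limit. Induction on $t$ in (9) gives the same for $\lambda(H^t_{\mathfrak m}(I^n))/n^d$ for all $t\le j$. The case $t=i+1$ is the theorem. ∎

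**Proof of Theorem D.** Use the same compactification. Up to a unit, each $g_l$ is the germ of a global section of a power of $H$. Choose $w_0\ge1$ with $\mathfrak m^{w_0}\subset(g_1,\dots,g_s)$, and put $w=sw_0$. Then $\mathfrak m^{wn}\subset(g_1^n,\dots,g_s^n)$ for all $n$.

On $V$, take the datum with $L=\mathcal O_V$ and sections $g_1,\dots,g_s,x_1^w,\dots,x_r^w$. The complex $K_n$ is exact away from $v$, and
$$H^{r+s}(V,K_n)=R/(g_1^n,\dots,g_s^n,x_1^{wn},\dots,x_r^{wn})=R/(g_1^n,\dots,g_s^n).$$
Theorem A′ gives the result. ∎
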